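\documentclass{amsart}

\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{ntn}{Notation}[section]
\newtheorem{dfn}[ntn]{Definition}
\newtheorem{cnv}[ntn]{Convention}
\theoremstyle{plain}
\newtheorem{lem}[ntn]{Lemma}
\newtheorem{thm}[ntn]{Theorem}
\newtheorem{cor}[ntn]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[ntn]{Remark}
\newtheorem{exa}[ntn]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\boldw}{\mathbf{w}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\lev}[1]{\langle #1\rangle}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\ddiv}{div}
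\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\trdeg}{trdeg}

\numberwithin{equation}{section}

\begin{document}

\title[The Torelli problem for hypergeometric systems]
{On the Torelli problem for hypergeometric systems and ample hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the set of lattice points in a polytope of large lattice
width. We show that the germ of the $A$-hypergeometric system at a
general point $p$ determines, up to birational equivalence, the
hypersurface with coefficient vector $p$. So does the rational Hodge
structure of this hypersurface, unless $p$ lies in a countable union of
varieties of codimension at least $\eps|A|$. We also prove such a
Torelli theorem in large codimension for the sufficiently ample
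hypersurfaces of an arbitrary smooth projective variety.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

Let $\Delta\subseteq\RR^n$ be a lattice polytope of dimension $n\ge 2$
and let $A=\Delta\cap\ZZ^n$. A point $p\in\CC^A$ defines the
hypersurface $Z_p=\{\sum_a p_at^a=0\}$ of the torus $(\CC^*)^n$.

\begin{dfn}
The \emph{width} of $\Delta$ is the least length of $\ell(\Delta)$,
where $\ell$ runs through the nonzero integral linear forms. For a
variety $Z$ of dimension $n-1$ with smooth projective model $\bar Z$,
let $H_\tr(Z)$ be the smallest Hodge substructure of
$H^{n-1}(\bar Z,\QQ)$ whose complexification contains
$H^{n-1,0}(\bar Z)$. It does not depend on the model.
\end{dfn}

The periods of the $Z_p$ are solutions of $A$-hypergeometric systems
$M_A(\beta)$, see \cite{GKZ,Bat}. Reichelt, Sevenheck and Walther
\cite[\S3.2]{RSW} bound the $b$-function of $M_A(\beta)$ at a generic
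point $p$ through the top degree of an Artinian graded ring $Q_A(p)$,
which governs the starting terms of the solutions. The multiplication of
this ring is also the derivative of the period map. We ask whether the
solutions near $p$, or the periods at $p$ alone, determine $Z_p$. This
is the Torelli problem. We prove the following statements, in which $w$
and $\eps>0$ depend only on $n$.
\begin{enumerate}
\item Among nondegenerate hypersurfaces whose Newton polytopes have
width at least $w$, the birational class of $Z_p$ is determined by the
germ of $M_A(\beta)$ at $p$, taken up to analytic changes of coordinates
and gauge. Here $\beta$ is arbitrary, and $p$ avoids a closed set of
codimension at least $\eps|A|$ (Theorem~\ref{thm-gkz}).
\item It is also determined by $H_\tr(Z_p)$, if $p$ avoids a countable
union of varieties of codimension at least $\eps|A|$
(Theorem~\ref{thm-toric}).
\item Let $Y$ be any smooth projective variety of dimension $n$ and let
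$L$ be sufficiently ample. A smooth $Z\in|L|$ is determined up to
isomorphism, among the smooth members of $|L|$, by $H_\tr(Z)$, if $Z$
avoids a countable union of varieties of codimension at least
$\eps h^0(L)$ (Theorem~\ref{thm-ample}). For polarized integral Hodge
structures the exceptional set can be taken closed
(Corollary~\ref{cor-period}).
\end{enumerate}

The generic Torelli theorem for hypersurfaces in $\PP^n$ is due to
Donagi \cite{Don}, who built on the infinitesimal method of Carlson and
Griffiths \cite{CaG}; most of the cases he left open were settled in
\cite{CoG,Voi,LZ}. Green \cite{Gre85} proved it for sufficiently ample
hypersurfaces in a variety $Y$ with very ample canonical bundle, and
there are versions for certain weighted projective and homogeneous
spaces \cite{DT,Kon}. For general Newton polytopes we know only of
infinitesimal results \cite{Gie}. Statement (3) removes the hypothesis
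on $K_Y$. Moreover, the generic theorems just quoted allow an
exceptional set of codimension one, whereas ours has codimension
proportional to the dimension of the linear system. To our knowledge
this is new even in $\PP^n$. The closest precedent concerns curves:
Marcucci, Naranjo and Pirola \cite{MNP} show that the Jacobian of a very
general member of a subvariety of $\mathcal M_g$ of codimension $k$ is
isogenous to no other Jacobian when $g>3k+4$.

Donagi's tool is the \emph{symmetrizer} of the derivative of the period
map. It often consists of scalars only, and along a subfamily one knows
only part of the derivative. We therefore study symmetrizers that are
defined merely on a subspace of small relative codimension.
Theorem~\ref{thm-sym} says that they are multiplications by rational
functions, up to an error of small rank. This recovers the function
field of the ambient variety, and then the hypersurface. Our use of
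Koszul complexes follows Donagi and Green \cite{DG,Gre84}. The passage
from Hodge structures to their variations is that of \cite{CDT} and
\cite[\S1.1]{Voi}, and the asymptotic view of Hodge loci of small
codimension goes back to Otwinowska \cite{Otw}.

The proofs argue by contradiction along a sequence of examples, so they
give no values for $w$ and $\eps$. They say nothing about polytopes of
small width, and they leave the global Torelli problem open.

\section{Basic notions}

Throughout, the base field is $\CC$ and $n\ge2$ is fixed. Polytopes
$\Delta,\Delta'$ are lattice polytopes of dimension $n$.

\subsection{$A$-hypergeometric systems at a point}\label{sec-gkz}

For $P\subseteq\RR^n$ let $\calL(P)$ be the span of the Laurent
monomials in $t_1,\ldots,t_n$ with exponents in $P$. We identify
$p\in\CC^A$ with $f=\sum p_at^a$ in $V=\calL(\Delta)$. Put
$\theta_i=t_i\,\del/\del t_i$ and
\begin{equation}\label{eq-w}
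w_0=f,\qquad w_i=\theta_if\quad(1\le i\le n),\qquad
\boldw G=w_0G+\cdots+w_nG
\end{equation}
for any space $G$ of functions.

The ring $\bar S=\bigoplus_j t_0^j\calL(j\Delta)$ is Cohen--Macaulay
\cite{Hoc}. Its subring generated by $t_0V$ is the toric ring
$S_A=\CC[\del_a\mid a\in A]/I_A$, where $\del_a\mapsto t_0t^a$. One
calls $f$ \emph{nondegenerate} if $t_0w_0,\ldots,t_0w_n$ is a system of
parameters of $\bar S$; this is equivalent to the usual condition on the
faces of $\Delta$ \cite[Thm.~4.8]{Bat}. In that case $Z_f$ is smooth and
irreducible, and its closure $\bar Z_f$ in a fixed projective toric
resolution of the toric variety of $\Delta$ is smooth \cite{Kho}. The
ring considered in \cite{RSW} is $Q_A(p)=S_A/(t_0w_0,\ldots,t_0w_n)$.

For $\beta\in\CC^{n+1}$, the system $M_A(\beta)$ in the variables $x_a$
is given by $I_A$ and the Euler operators
$\sum_a a_ix_a\del_a-\beta_i$, where $0\le i\le n$ and $a_0=1$.

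\begin{lem}\label{lem-symbol}
Let $p$ be nondegenerate, and view $q\in\Sym^2V$ as a quadratic form in
the $\del_a$. The image of $q$ in $\calL(2\Delta)$ lies in $\boldw V$ if
and only if there is an operator $P=q+(\text{lower order terms})$ with
$(P\bullet\phi)(p)=0$ for all solutions $\phi$ of $M_A(\beta)$ near $p$.
\end{lem}

\begin{proof}
Since $Q_A(p)$ is Artinian, $M_A(\beta)$ is a connection near $p$, and
its fiber at $p$ is dual to the space of solutions. This fiber is
$S_A/\sum_i D_iS_A$, where $D_i=t_0w_i+t_i\,\del/\del t_i-\beta_i$. So
$P$ exists exactly when the image of $q$ is the quadratic part of an
element of $\sum D_iS_A$ of degree at most two. Elements of
$t_0^2\boldw V$ clearly have this property. Conversely, the $D_i$ commute
and their leading terms form a regular sequence on $\bar S$. Hence the
leading forms of $\sum D_i\bar S$ lie in $\sum t_0w_i\bar S$, whose part
of degree two is $t_0^2\boldw V$.
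\end{proof}

\subsection{Hodge loci}

Let $(\bar Z_f)_{f\in S}$ and $(\bar Z'_{f'})_{f'\in S'}$ be smooth
projective families of $(n-1)$-folds over smooth varieties. For a tangent
vector $v$ of the base, $\nabla_v\colon H^{n-1,0}\to H^{n-2,1}$ denotes
the map induced by the Gauss--Manin connection. Let
$\calR\subseteq S\times S'$ be the set of pairs with
$H_\tr(\bar Z_f)\cong H_\tr(\bar Z'_{f'})$.

\begin{lem}\label{lem-hodge}
The set $\calR$ is a countable union of closed subvarieties. Let
$(f,f')$ be a smooth point of a subvariety $\Gamma\subseteq\calR$. Then
there is an isomorphism
$\psi\colon H^{n-1,0}(\bar Z'_{f'})\to H^{n-1,0}(\bar Z_f)$ such that
\[
\sum_i\nabla_{v_i}\psi(u_i)=0\iff\sum_i\nabla_{v'_i}u_i=0
\]
for all forms $u_i$ and all vectors $(v_i,v_i')$ tangent to $\Gamma$ at
$(f,f')$.
\end{lem}

\begin{proof}
By semisimplicity, a pair lies in $\calR$ exactly when there are
morphisms $\psi,\psi^-$ of rational Hodge structures between the two
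groups $H^{n-1}$, in opposite directions, that are mutually inverse on
$H^{n-1,0}$. By \cite{CDK}, the locus of all pairs of morphisms is a
countable union of algebraic varieties finite over $S\times S'$. The
ranks of $\psi\psi^--1$ and $\psi^-\psi-1$ on $H^{n-1,0}$ are locally
constant on this locus. This gives the first claim. By Baire's theorem,
a single flat pair $(\psi,\psi^-)$ works on an entire contractible
neighborhood of $(f,f')$ in $\Gamma$. Both maps then commute with
$\nabla$ along $\Gamma$, which gives the second claim.
\end{proof}

\subsection{Frames}

We now set up a language that covers wide polytopes and ample line
bundles at the same time.

\begin{cnv}\label{cnv-seq}
All objects depend on an index $\nu\to\infty$, which is suppressed. The
symbols $o(\cdot)$ and $\sim$ refer to this limit, and assertions are
meant for $\nu\gg0$. If an assertion holds eventually for every choice
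of elements $h_\nu\in G_\nu$, then it holds eventually for all elements
of $G_\nu$ at once; otherwise one could choose a sequence of
counterexamples.
\end{cnv}

Consider the following data:
\begin{itemize}
\item a normal projective $n$-fold $Y$ with function field $F$, an
effective Cartier divisor $D$, and an integer $d\to\infty$;
\item a smooth affine open set $X\subseteq Y\smallsetminus D$, with
commuting vector fields $\theta_1,\ldots,\theta_n$ that trivialize $T_X$;
\item a function $f\in\calO(X)$ whose zero scheme $Z$ is smooth and
irreducible.
\end{itemize}
Put $F_j=H^0(Y,jD)\subseteq F$ and $N=\dim F_d$, and define $w_i$ and
$\boldw G$ by \eqref{eq-w}. Let $W=\CC^{n+1}$, and let $\iota$ be the
Koszul differential of $w_0,\ldots,w_n$ on $\bigwedge^\bullet W\otimes F$.

\begin{ntn}
For $l=0,1,2$, the symbol $F\lev l$ stands for a space
\[
a^{-1}F_{ld+s}\qquad\text{with } s=o(d)\text{ and }0\ne a\in F_s.
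\]
Like the constant in an $O(\cdot)$, the pair $(a,s)$ may change from one
occurrence to the next. In a hypothesis it is arbitrary. In a conclusion
it depends only on the spaces named in the hypothesis, and never on
individual elements of these spaces or on maps between them. For
example, $F\lev l+F\lev l\subseteq F\lev l$ and
$F\lev lF\lev{l'}\subseteq F\lev{l+l'}$.

An element or subspace of $F$ is \emph{small} if it lies in some
$F\lev0$. A subspace of some $F\lev1$ is \emph{big} if its dimension is
$\sim N$.
\end{ntn}

\begin{dfn}
The data form a \emph{frame} if the following hold.
\begin{enumerate}
\item[(F1)] There are a transcendence basis $z_1,\ldots,z_n\in F_1$ and
a basis $b_1,\ldots,b_e\in F_{n+1}$ of $F$ over $\CC(z)$ such that
$F_j\subseteq\bigoplus_i\CC[z]_{\le j}\,b_i$ for all $j$.
\item[(F2)] One has $f\in F\lev1$ and $\theta_iF\lev l\subseteq F\lev l$.
The algebra $\calO(X)$ is generated by a small space, and $\ord_Zh=0$
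for every small $h\neq0$.
\item[(F3)] For $i\ge1$, every $\iota$-cycle in
$\bigwedge^iW\otimes F\lev2$ lies in
$\iota(\bigwedge^{i+1}W\otimes F\lev1)$.
\end{enumerate}
A \emph{Jacobian space} is a subspace $J\subseteq F$ with
$\boldw G\subseteq J\subseteq\boldw F\lev1$ for some big $G$.
\end{dfn}

By (F1), $e\binom{j-1}n\le\dim F_j\le e\binom{j+n}n$. Hence
$\dim F_j\sim(j/d)^nN$ whenever $j\to\infty$, and
$\dim F\lev l=(l^n+o(1))N$. In particular, $\dim\boldw F\lev0=o(N)$. Two
big spaces lie in a common $F\lev1$, so their intersection is big. Sums,
products and quotients of two small elements are small. If $U$ is big and
$h\ne0$ is small, then $hU$ is big.

\begin{lem}\label{lem-small}
In any frame:
\begin{enumerate}
\item a finite-dimensional space $G\subseteq F$ is small if each of its
elements is small;
\item $\iota$ is injective on $W\otimes F\lev0$; that is, $w_0,\ldots,w_n$
satisfy no linear relation with small coefficients.
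\end{enumerate}
\end{lem}

\begin{proof}
(1) The polar divisor of a general $h\in G$ dominates the polar divisors
of all elements of $G$. Write $h=c/a$ with $a,c\in F_s$. Then
$\ddiv(a)+sD$ dominates the polar divisor of $h$, so $aG\subseteq F_s$.

(2) Let $c\ne0$ be a small cycle. By (F3), the coordinates of all
elements of $cF_{2d}$ lie in $\boldw F\lev1$. Comparing dimensions gives
$2^n\le n+1$, which is false.
\end{proof}

\begin{dfn}
An element $h\in F$ is \emph{free} if no nonzero polynomial of degree at
most two with small coefficients vanishes at
$(h,\theta_ih,\theta_i\theta_jh)_{i\le j}$.
\end{dfn}

\begin{lem}\label{lem-free}
Suppose that $Y$, $D$, the $\theta_i$ and a big space $V$ are defined
over a subfield $\kk\subseteq\CC$. Let $\kk(h)$ be generated by the
coordinates of $h\in V$. If $\trdeg_\kk\kk(h)\sim N$, then $h$ is free.
\end{lem}

\begin{proof}
Otherwise, clear denominators and choose a nonzero relation $\Psi$ of
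least degree with coefficients in $F_s$, where $s=o(d)$. The coordinates
of these coefficients generate an extension $\kk_1$ of $\kk$ of
transcendence degree $o(N)$. The derivations of $\CC$ over $\kk_1$ act on
$F$ and commute with the $\theta_i$. Applied to $h$, they give a subspace
$U\subseteq V$ of dimension $\trdeg_{\kk_1}\kk_1(h)$. Thus $U$ is big.

The linearization of $\Psi$ at $h$ is a linear differential operator
that kills $U$. It has order $r\le2$, and it is nonzero because $\Psi$
has least degree. Some $r$-fold commutator of this operator with
functions among the $z_i$ is therefore a nonzero element of $F$. This
element kills every $u$ such that $u$, all $z_iu$ and all $z_iz_ju$ lie
in $U$. These $u$ form a big space, a contradiction.
\end{proof}

\section{Restricting symmetrizers to a subspace}

Fix a frame. A \emph{symmetrizer} on a big space $U$ is a linear map
$P\colon U\to F\lev1$ with
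\[
uP(v)-vP(u)\in\boldw F\lev1\qquad\text{for all }u,v\in U.
\]
In this section we determine all symmetrizers. An example shows what to
expect.

\begin{exa}
Let $V$ be the space of polynomials of degree at most $d\gg0$ in
$t_1,\ldots,t_n$, and let $f=1+t_1^d+\cdots+t_n^d$. With
$\theta_i=t_i\,\del/\del t_i$, the $w_i$ span the same space as
$1,t_1^d,\ldots,t_n^d$. The only symmetrizers in Donagi's sense of the
product $Q_A(p)_1\times Q_A(p)_1\to Q_A(p)_2$ are the scalars \cite{DG}.
However, multiplication by $t_1$ maps the polynomials of degree less than
$d$ into $V$, and these have relative codimension $n/(d+n)$. In the same
way, every rational function of degree $o(d)$ gives a symmetrizer on a
big subspace of $V$.

Passing to subspaces causes errors. The monomial $t_1^{d-1}$ is nonzero
in $Q_A(p)$, but it multiplies the big space $V\cap t_1V$ into
$\boldw V$. It is a small multiple of $w_1$, and we will see that all
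errors are of this kind. The idea is that any big space, however
irregular, contains a small multiple of the space of polynomials of
degree at most $k$ in $t_1^m,\ldots,t_n^m$, where $km\sim d$ and $k$
grows slowly. On that space Koszul cohomology can be computed.
\end{exa}

\begin{ntn}\label{ntn-net}
Let $k\to\infty$ with $k\le\sqrt d$. Put $m=\lfloor d/(k+1)\rfloor$ and
$y_i=z_i^m$. Let $R=\CC[y_0,\ldots,y_n]$ be the graded polynomial ring,
and embed each $R_j$ in $F$ by setting $y_0=1$. The elements
$z^\gamma b_i$ with $0\le\gamma_1,\ldots,\gamma_n<m$ form a basis of $F$
over $\CC(y_1,\ldots,y_n)$. Their span $B$ is small and contains
$F_{m-1}$. By (F1), every $F\lev l$ satisfies
\begin{equation}\label{eq-net}
F\lev l\subseteq a^{-1}R_{lk+j}B\qquad\text{with $a$ small and }j=o(k).
\end{equation}
Conversely, the right side of \eqref{eq-net} lies in some $F\lev l$.

For $G\subseteq F$ let $C^p(G)=\Hom(\bigwedge^pR_k,G)$, and let
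$C^{-1}=0$. The differential of $C^\bullet(F)$ is
\[
(\delta\eta)(\mu_0,\ldots,\mu_p)=
\sum_i(-1)^i\mu_i\,\eta(\mu_0,\ldots,\widehat{\mu_i},\ldots,\mu_p).
\]
\end{ntn}

We call $k$ \emph{adapted} to a big space $U$ if the codimension $c$ of
$U\cap F_d$ in $F_d$ satisfies $k^{2n}c=o(N)$. Such $k$ exist, since
$c=o(N)$.

\begin{lem}\label{lem-net}
Let $k$ be adapted to $U$, and let
$G_0=\{g\in F_{m-1}\mid gR_k\subseteq U\}$. Then
$\dim G_0R_k\sim N/n!$. In particular, $G_0\ne0$.
\end{lem}

\begin{proof}
We have $F_{m-1}R_k\subseteq F_d$ and $\dim F_{m-1}\sim N/k^n$. The
subspace $G_0$ is cut out by at most $c\dim R_k=o(N/k^n)$ linear
conditions. Finally, $G_0\otimes R_k\to F$ is injective because
$G_0\subseteq B$.
\end{proof}

\begin{lem}\label{lem-koszul}
For $0\le p\le n+2$, every cocycle in $C^p(F\lev1)$ lies in
$\delta C^{p-1}(F\lev0)$.
\end{lem}

\begin{proof}
Expand in the basis $a^{-1}z^\gamma b_i$. By \eqref{eq-net} it suffices
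to show that
\[
C^{p-1}(R_j)\longrightarrow C^p(R_{k+j})\longrightarrow C^{p+1}(R_{2k+j})
\]
is exact for $0\le j=o(k)$. This follows from Green's duality and
vanishing theorems \cite{Gre84}; we give the argument.

The sheaves $\bigwedge^qR_k^*\otimes\calO(j+(q-p+1)k)$, for $q\ge0$, form
an exact complex on $\PP^n$, and they have cohomology only in degrees $0$
and $n$. So the cohomology in question equals that of the complex of the
groups $H^n$ at the place $q=p-n-1$. It vanishes if $q<0$. For $q=0,1$ it
is dual to the homology of
\[
\textstyle\bigwedge^{q+1}R_k\otimes R_r\longrightarrow
\bigwedge^qR_k\otimes R_{r+k}\longrightarrow
\bigwedge^{q-1}R_k\otimes R_{r+2k},
\]
where $r=(n-1)k-j-n-1$. Since $n\ge2$, we have $r\ge1$. Exactness is
clear for $q=0$. For $q=1$ fix a monomial $\pi$ of degree $r+2k$. The
cycles of this multidegree are spanned by the differences
$\mu\otimes\pi/\mu-\mu'\otimes\pi/\mu'$, and such a difference is a
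boundary if $\mu\mu'$ divides $\pi$. Exactness follows because the
$k$-subsets of a set with $2k+r$ elements, joined when disjoint, form a
connected graph.
\end{proof}

\begin{lem}\label{lem-chase}
Let $p\in\{0,1\}$ and $\eta\in C^p(F\lev1)$. If
$\delta\eta\in C^{p+1}(\boldw F\lev1)$, then
\[
\eta\in\delta C^{p-1}(F\lev0)+C^p(\boldw F\lev0).
\]
\end{lem}

\begin{proof}
The operators $\delta$ and $\iota$ commute on
$\bigwedge^\bullet W\otimes C^\bullet(F)$. Starting from $\eta_0=\eta$,
we find $\eta_i\in\bigwedge^iW\otimes C^{p+i}(F\lev1)$ with
$\delta\eta_i=\iota\eta_{i+1}$. Indeed, $\eta_1$ exists by hypothesis.
For $i\ge1$, the element $\delta\eta_i$ is an $\iota$-cycle with
coefficients in $F\lev2$, so (F3) gives $\eta_{i+1}$. Note that
$\eta_{n+2}=0$.

Starting from $\zeta_{n+2}=0$, we now find
$\zeta_i\in\bigwedge^iW\otimes C^{p+i-1}(F\lev0)$ with
$\eta_i=\iota\zeta_{i+1}+\delta\zeta_i$, by descending induction. Given
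this equation for $i+1$, the element $\eta_i-\iota\zeta_{i+1}$ is a
$\delta$-cocycle with coefficients in $F\lev1$. Its degree is
$p+i\le n+2$, so Lemma~\ref{lem-koszul} gives $\zeta_i$. The equation for
$i=0$ is the claim.
\end{proof}

\begin{thm}\label{thm-sym}
Let $U$ be big.
\begin{enumerate}
\item If $h\in F\lev1$ and $hU\subseteq\boldw F\lev1$, then
$h\in\boldw F\lev0$.
\item If $P$ is a symmetrizer on $U$, then there is $\sigma\in F\lev0$
such that $P(u)-\sigma u\in\boldw F\lev0$ for all $u\in U$.
\end{enumerate}
The spaces $F\lev0$ can be chosen independently of $h$ and $P$.
\end{thm}

\begin{proof}
Take $k$ adapted to $U$, and a small $g\neq0$ with $gR_k\subseteq U$. In
(1) we have $hR_k\subseteq\boldw F\lev1$, so Lemma~\ref{lem-chase}
applies with $p=0$.

In (2), apply Lemma~\ref{lem-chase} with $p=1$ to $\eta(\mu)=P(g\mu)$. It
gives a small $\sigma$ with $P(g\mu)-\sigma g\mu\in\boldw F\lev0$ for all
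$\mu\in R_k$. For any $u\in U$ we then have
\[
g\mu\,(P(u)-\sigma u)\equiv u\,(P(g\mu)-\sigma g\mu)\equiv0
\pmod{\boldw F\lev1}.
\]
Now apply Lemma~\ref{lem-chase} with $p=0$ to $P(u)-\sigma u$.
\end{proof}

We will need to know that small errors do not accumulate under repeated
multiplication by the $y_i$.

\begin{lem}\label{lem-ext}
Let $\ell\colon R_k\to F$ be linear, with
$\ell(y_i\mu)-y_i\ell(\mu)\in F\lev0$ for all $i$ and all
$\mu\in R_{k-1}$. Then there is $\lambda\in F$ with
$\ell(\mu)-\lambda\mu\in F\lev0$ for all $\mu\in R_k$.
\end{lem}

\begin{proof}
By \eqref{eq-net} we may assume that $\ell$ has values in
$\CC(y_1,\ldots,y_n)$ and that the differences lie in $R_j$, with
$j=o(k)$. Homogenize the values of $\ell$ to degree $j$, and extend it to
an $R$-linear map $R\otimes R_k\to\Frac R$. Let
$\mathfrak m=(y_0,\ldots,y_n)$. The kernel of
$R\otimes R_k\to\mathfrak m^k$ is generated by the elements
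$y_i\otimes y_l\mu-y_l\otimes y_i\mu$, so $\ell$ maps this kernel into
$R$. Since $R$ has depth at least three,
$\Ext^1_R(\mathfrak m^k,R)=\Ext^2_R(R/\mathfrak m^k,R)=0$. Hence there is
an $R$-linear $\ell_0$ that agrees with $\ell$ on the kernel and maps
$R_k$ into $R_j$. The difference $\ell-\ell_0$ is an $R$-linear map
$\mathfrak m^k\to\Frac R$, and so it is multiplication by a rational
function.
\end{proof}

\section{Recovering the hypersurface}

\subsection{Comparison of two frames}

We consider two frames and mark the data of the second with a prime. The
integers $d$ and $d'$ need not be related.

\begin{thm}\label{thm-main}
Suppose that $N'\sim N$ and that $f$ is free. Let $U,T\subseteq F$ and
$U',T'\subseteq F'$ be big, let $J,J'$ be Jacobian spaces, and let
$\alpha\colon U'\to U$ and $\tau\colon T'\to T$ be linear isomorphisms.
Assume that
\begin{equation}\label{eq-match}
\sum_iu_iv_i\in J'\iff\sum_i\alpha(u_i)\tau(v_i)\in J
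\qquad\text{for all }\sum_i u_i\otimes v_i\in U'\otimes T'.
\end{equation}
Then for $\nu\gg0$ there is a birational map $X\dashrightarrow X'$ that
maps $Z$ birationally onto $Z'$.
\end{thm}

\begin{proof}
\emph{Step 1: transport of small functions.}
For $h\in F'$ put $U'_h=\{u\in U'\mid hu\in T'\}$. We say that
$\sigma(h)\in F$ is defined if $\tau(hu)=\sigma(h)\alpha(u)$ for all $u$
in some subspace of $U'_h$ of dimension greater than $\frac12\dim U'$.
This condition makes sense for each single $\nu$. It determines
$\sigma(h)$, since two such subspaces meet nontrivially.

Let $H\subseteq F'$ be small, and let $U'_*\subseteq U'$ be big with
$HU'_*\subseteq T'$. For $h\in H$, apply \eqref{eq-match} to the
identities $u\cdot hv-v\cdot hu=0$. It shows that
$\alpha(u)\mapsto\tau(hu)$ is a symmetrizer on $\alpha(U'_*)$. By
Theorem~\ref{thm-sym}, this map differs from multiplication by a small
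function by a map into $\boldw F\lev0$. That space has dimension $o(N)$,
so the difference vanishes on a big subspace. Therefore $\sigma(h)$ is
defined and small, and
\begin{equation}\label{eq-sigma}
\tau(hu)-\sigma(h)\alpha(u)\in\boldw F\lev0
\qquad\text{for all }h\in H,\ u\in U'_*.
\end{equation}
In particular this applies to any small $h$, with $U'_*=U'_h$.

Intersecting big subspaces shows that $\sigma$ is $\CC$-linear on small
elements. Since $\tau$ is injective, $\sigma(h)\ne0$ for $h\ne0$. Put
$\varphi(h)=\sigma(h)/\sigma(1)$. For small $h$ and for $u$ in a big
subspace we have $\sigma(h)\alpha(u)=\tau(hu)=\sigma(1)\alpha(hu)$, so
\begin{equation}\label{eq-phi}
\alpha(hu)=\varphi(h)\alpha(u).
\end{equation}
This shows that $\varphi$ is multiplicative on small elements. Freeness
of $f$ has not been used so far. Exchanging the two frames thus gives a
map $\varphi'$ on the small elements of $F$, and \eqref{eq-phi} shows
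that $\varphi$ and $\varphi'$ are mutually inverse.

\smallskip
\emph{Step 2: the function fields agree.}
By (F1), the ring $O'=\bigcup_jF'_j$ equals $\bigoplus_i\CC[z']b'_i$.
Define $\Phi\colon O'\to F$ by
\[
\Phi\Bigl(\sum_iP_i(z')b'_i\Bigr)=
\sum_iP_i(\varphi(z'_1),\ldots,\varphi(z'_n))\,\varphi(b'_i).
\]
Let $s=o(d')$. By Convention~\ref{cnv-seq}, $\varphi$ is linear on
$F'_{s+n+1}$ and multiplicative on all pairs of its elements. By (F1),
this implies $\Phi=\varphi$ on $F'_s$. Applying this to the products
$b'_ib'_l$ shows that $\Phi$ is a ring homomorphism.

For small $h\in F$ write $\varphi'(h)=c/a$ with $a,c\in F'_s$. Then
$h=\Phi(c)/\Phi(a)$. As $F_{n+1}$ generates $F$, the image of $\Phi$ has
fraction field $F$. Both fields have transcendence degree $n$, so $\Phi$
is injective and extends to an isomorphism $F'\to F$.

From now on we identify $F'$ with $F$ through $\Phi$. The two frames have
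the same small elements, and by Lemma~\ref{lem-small}(1) they have the
same small spaces. Moreover, $\sigma(h)=\sigma(1)h$ for small $h$.

\smallskip
\emph{Step 3: $\alpha$ is nearly a multiplication.}
In this step and the next, $k,R,y_i,B$ refer to
Notation~\ref{ntn-net} in the \emph{second} frame, with $k$ adapted to
$U'\cap T'$. Let $G_0$ be given by Lemma~\ref{lem-net}, so that
$G_0R_k\subseteq U'\cap T'$. We claim that there are nonzero $g\in G_0$
and $\lambda\in F$ with
\begin{equation}\label{eq-lambda}
\alpha(g\mu)-\lambda\mu\in\boldw F\lev0\qquad\text{for all }\mu\in R_k.
\end{equation}

Take any $g\in G_0$. For $\mu\in R_{k-1}$, apply \eqref{eq-sigma} to the
pairs $(h,u)=(y_i,g\mu)$ and $(1,gy_i\mu)$. This gives
\[
\alpha(gy_i\mu)-y_i\alpha(g\mu)=\iota\,e_i(\mu)
\qquad\text{with } e_i(\mu)\in W\otimes F\lev0.
\]
For $\mu\in R_{k-2}$, the element $e_i(y_l\mu)+y_ie_l(\mu)$ is mapped by
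$\iota$ to $\alpha(gy_iy_l\mu)-y_iy_l\alpha(g\mu)$. By
Lemma~\ref{lem-small}(2), it is therefore symmetric in $i$ and $l$. Hence
the rules $\ell(1)=0$ and $\ell(y_i\mu)=y_i\ell(\mu)+e_i(\mu)$, for
monomials $\mu$, consistently define a linear map
$\ell\colon R_k\to W\otimes F$. By induction on the degree,
$\alpha(g\mu)=\alpha(g)\mu+\iota\ell(\mu)$. Applying Lemma~\ref{lem-ext}
to the coordinates of $\ell$ gives \eqref{eq-lambda} for some
$\lambda=\lambda(g)$, with $F\lev0$ independent of $g$.

If $\lambda(g)$ were zero for all $g\neq0$, then $\alpha(G_0R_k)$ would
lie in $\boldw F\lev0$. This is impossible, as its dimension is
$\sim N/n!$. The claim follows.

\smallskip
\emph{Step 4: the Jacobian spaces.}
We show that
\begin{equation}\label{eq-jac}
\lambda w'_j\in\boldw F\lev0\qquad(0\le j\le n).
\end{equation}
By \eqref{eq-net} we can write $w'_j=\sum_\mu q_\mu\mu$, where $\mu$ runs
through the monomials of $R_k$. Here $q_\mu=c_\mu/a$, with $a$ and all
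$c_\mu$ in one space $F'_s$, $s=o(d')$. For $u_0\in F'_{d'-s}$, all
products $c_\mu u_0$ lie in $F'_{d'}$. As $k$ is adapted to $U'\cap T'$,
they all lie in $T'$ once $u_0$ satisfies $o(N)$ linear conditions. Let
$G'$ be a big space with $\boldw'G'\subseteq J'$. Taking $u=au_0$, we see
that
\[
U'_*=\{u\in U'\mid gu\in G'\text{ and }q_\mu u\in T'\text{ for all }\mu\}
\]
is big.

For $u\in U'_*$ we have $\sum_\mu(g\mu)(q_\mu u)=w'_j\,gu\in J'$. So
\eqref{eq-match} gives $\sum_\mu\alpha(g\mu)\tau(q_\mu u)\in J$. Put
$h=\sum_\mu q_\mu\alpha(g\mu)\in F\lev1$. By \eqref{eq-sigma}, with $H$
the span of the $q_\mu$, we obtain
$h\,\alpha(U'_*)\subseteq\boldw F\lev1$. Theorem~\ref{thm-sym}(1) now
gives $h\in\boldw F\lev0$. On the other hand,
$h-\lambda w'_j\in\boldw F\lev0$ by \eqref{eq-lambda}. This proves
\eqref{eq-jac}.

\smallskip
\emph{Step 5: logarithmic derivatives.}
The matrices $(\theta_iz'_l)$ and $(\theta'_iz'_l)$ are invertible and
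have small entries. So the $\theta_i$ and the $\theta'_i$ are linear
combinations of one another with small coefficients. By
Lemma~\ref{lem-small}(2) in the second frame, the functions
$\theta_if'/f'$ are not all small.

Introduce indeterminates $\xi,\xi_i,\xi_{il}=\xi_{li}$ for $f$ and its
derivatives, with $\theta_i\xi=\xi_i$ and $\theta_l\xi_i=\xi_{il}$. By
\eqref{eq-jac}, there are linear forms $\Theta_0\neq0$ and
$\Theta_1,\ldots,\Theta_n$ in $\xi,\xi_1,\ldots,\xi_n$, with small
coefficients, whose values at $f$ are $\lambda f'$ and
$\lambda\theta_if'$. The identities
$\theta_l(\theta_if'/f')=\theta_i(\theta_lf'/f')$ say that
\[
\Theta_0\,(\theta_l\Theta_i-\theta_i\Theta_l)
=\Theta_i\,\theta_l\Theta_0-\Theta_l\,\theta_i\Theta_0
\]
holds at $f$. Since $f$ is free, it holds as an identity of polynomials.
In particular,
\begin{equation}\label{eq-closed}
\Theta_i\,\theta_l\Theta_0\equiv\Theta_l\,\theta_i\Theta_0\pmod{\Theta_0}.
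\end{equation}

Write $\Theta_0=c_0\xi+\sum_rc_r\xi_r$, and suppose that
$(c_1,\ldots,c_n)\ne0$. The second order parts $\sum_rc_r\xi_{rl}$ of the
forms $\theta_l\Theta_0$ are then linearly independent. As $n\ge2$,
comparing these parts in \eqref{eq-closed} shows that $\Theta_0$ divides
every $\Theta_i$. But then all $\theta_if'/f'$ are small, which is false.
Hence $\Theta_0=c_0\xi$, and \eqref{eq-closed} reads
$\Theta_i\xi_l\equiv\Theta_l\xi_i$ modulo $\xi$. It follows that
\begin{equation}\label{eq-dlog}
\frac{\theta_if'}{f'}=\kappa\,\frac{\theta_if}{f}+\omega_i
\qquad(1\le i\le n)
\end{equation}
with small $\kappa$ and $\omega_i$. Again $\kappa\neq0$, since the left
sides are not all small.

\smallskip
\emph{Step 6: the hypersurfaces.}
By (F2), nonzero small elements are units in the discrete valuation ring
$\calO_{X,Z}$. Since $Z$ is smooth, some $\theta_if/f$ has a pole along
$Z$, and by \eqref{eq-dlog} so does $\theta_if'/f'$. As $\theta_i$
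preserves $\calO_{X,Z}$, the function $f'$ is not a unit of this ring.

The algebra $\calO(X')$ is generated by small elements, so it lies in
$\calO_{X,Z}$. Let $\mathfrak p\ni f'$ be its intersection with the
maximal ideal. The local ring $\calO(X')_{\mathfrak p}$ contains all
small elements, and hence it contains $\calO(X)$. It is dominated by
$\calO_{X,Z}$, so the two rings are equal. Thus $\mathfrak p$ has height
one, and it is the ideal of $Z'$. We conclude that
$\calO_{X',Z'}=\calO_{X,Z}$.
\end{proof}

\subsection{Comparison of Hodge structures}

\begin{dfn}
A \emph{Hodge frame} is a frame together with
\begin{itemize}
\item big spaces $V\ni f$ and $U$, and a Jacobian space $J$;
\item a smooth projective family over a Zariski open neighborhood $S$ of
$f$ in $V$, whose fiber $\bar Z_f$ is birational to $Z$;
\item an embedding $U\subseteq H^{n-1,0}(\bar Z_f)$ of codimension $o(N)$,
\end{itemize}
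such that for $u_i\in U$ and $v_i\in V$,
\begin{equation}\label{eq-ivhs}
\sum_i\nabla_{v_i}u_i=0\iff\sum_iu_iv_i\in J.
\end{equation}
\end{dfn}

Given two Hodge frames, write $\calR\subseteq S\times S'$ as a countable
union of closed subvarieties, as in Lemma~\ref{lem-hodge}. A \emph{field
of definition} is a countable algebraically closed field
$\kk\subseteq\CC$ over which these subvarieties, as well as
$Y,D,\theta_i,V,S,V',S'$, are defined.

\begin{cor}\label{cor-hodge}
Let two Hodge frames have field of definition $\kk$. Suppose that
$H_\tr(Z)\cong H_\tr(Z')$ and $\trdeg_\kk\kk(f)\sim N$. Then the
conclusion of Theorem~\ref{thm-main} holds.
\end{cor}

\begin{proof}
Lemma~\ref{lem-free} shows that $f$ is free. Both $N$ and $N'$ are
asymptotic to $h^{n-1,0}(\bar Z_f)$, so $N'\sim N$. Let $\Gamma$ be the
smallest closed subvariety of $S\times S'$ that is defined over $\kk$ and
contains $(f,f')$. Then $\Gamma\subseteq\calR$, and $(f,f')$ is a smooth
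point of $\Gamma$. The tangent space at this point projects onto a
subspace $V_1\subseteq V$ of dimension $\trdeg_\kk\kk(f)$. So $V_1$ is
big. Choose a linear section $v\mapsto(v,v')$ of the projection.

Take $\psi$ from Lemma~\ref{lem-hodge}. After shrinking $U$ and $U'$ to
big subspaces, $\psi$ induces an isomorphism $\alpha\colon U'\to U$. If
$v'=0$, then $vU\subseteq J$ by Lemma~\ref{lem-hodge} and
\eqref{eq-ivhs}. By Theorem~\ref{thm-sym}(1), the kernel of $v\mapsto v'$
therefore has dimension $o(N)$. A complement $T\subseteq V_1$ of this
kernel is big, and so is its image $T'\subseteq V'$. Put $\tau(v')=v$.
Then \eqref{eq-match} follows from Lemma~\ref{lem-hodge} and
\eqref{eq-ivhs}.
\end{proof}

\section{Torelli theorems}

It remains to construct frames. In both constructions, (F1) comes from
the following lemma.

\begin{lem}\label{lem-F1}
Let $D=2D_0$, where $D_0$ is effective and $M=\calO_Y(D_0)$ is ample and
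globally generated. Suppose that $H^n(M)=0$, and that $H^i(M^j)=0$ for
$0<i<n$ and all odd $j$. Then \textup{(F1)} holds.
\end{lem}

\begin{proof}
Choose sections $s_0,\ldots,s_n$ of $M^2$ without common zero, with
$\ddiv(s_0)=D$. The module $\bigoplus_jH^0(M^{2j+1})$ is finite over
$\CC[s_0,\ldots,s_n]$ and has depth $n+1$, so it is free. Its generators
have degrees between $0$ and $n$, since $H^0(M^{-1})=H^n(M)=0$. Let the
$b_i$ be these generators, viewed as rational functions, and let
$z_i=s_i/s_0$.
\end{proof}

\subsection{The hypergeometric system at a point}

\begin{lem}\label{lem-toric}
Let $\Delta$ have width tending to infinity, and let $f$ be
nondegenerate. After a lattice translation of $\Delta$, there is a frame
with $X=(\CC^*)^n$, with $\theta_i=t_i\,\del/\del t_i$, and with the
given $f$, such that:
\begin{enumerate}
\item the spaces $V=\calL(\Delta)$ and
$U=\calL(\operatorname{int}\Delta)$, the space $J=\boldw V$, and the
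family $(\bar Z_f)$ make it a Hodge frame;
\item $\calL(\eps(\Delta-\Delta))$ is small if $\eps\to0$, and for fixed
$\eps>0$ it contains every $F_s$ with $s=o(d)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $K$ be the translate of $\Delta$ with centroid $0$, so that
$-K\subseteq nK$. By the flatness theorem \cite{KL}, a convex body
without lattice points has width bounded in terms of $n$. Hence there is
$\rho\to0$ such that every translate of $\pm\rho K$ contains a lattice
point. After a lattice translation the centroid of $\Delta$ lies in
$\rho K$, and then $(1-n\rho)K\subseteq\Delta\subseteq(1+\rho)K$.

Choose $d\to\infty$ with $d\rho\to0$. Put $r=(1+\rho)/(2d)+(n+1)\rho$,
and let $P$ be the convex hull of $rK\cap\ZZ^n$. For each
$x\in(r-\rho)K$, the set $x+\rho K$ contains a lattice point of $rK$.
Comparing support functions gives $P\supseteq(r-(n+1)\rho)K$. Therefore
\begin{equation}\label{eq-sandwich}
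\Delta\subseteq 2dP\subseteq(1+o(1))\Delta,
\end{equation}
and $0$ is interior to both $P$ and $\Delta$.

Let $(Y,D_0)$ be the polarized toric variety of $P$, and let $D=2D_0$.
Then $F_j=\calL(2jP)$. Powers of an ample line bundle on a toric variety
have no intermediate cohomology, and positive powers have no higher
cohomology. So Lemma~\ref{lem-F1} gives (F1). Now \eqref{eq-sandwich}
shows that $U$ and $V$ are big. Together with
$\Delta\subseteq\Delta-\Delta\subseteq(n+1)K$, it also gives (2). For
(F2), note that $\calO(X)=\bigcup F_j$ is generated by $F_{n+1}$, and
that a nonzero element of $F_s$ has too small a Newton polytope to be
divisible by $f$.

For (F3), clear denominators. A cycle then has coefficients in
$\calL((2+1/q)\Delta)$, for some integer $q\to\infty$. The normal
semigroup ring $\bigoplus_j\calL((j/q)\Delta)$ is Cohen--Macaulay
\cite{Hoc}, and it is finite over $\bar S$. So the $w_i$, placed in degree
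$q$, form a regular sequence on it. Hence our cycle is the boundary of an
element with coefficients in $\calL((1+1/q)\Delta)\subseteq F\lev1$.

It remains to check \eqref{eq-ivhs}. The residues of the forms
$\frac uf\frac{dt_1}{t_1}\wedge\cdots\wedge\frac{dt_n}{t_n}$ identify $U$
with $H^{n-1,0}(\bar Z_f)$, see \cite{Kho}. By Batyrev's theorem
\cite{Bat}, the residues of the forms with denominator $f^2$ identify
$\calL(2\Delta)/\boldw V$ with the graded piece of index $n-2$ of the
Hodge filtration on $H^{n-1}(Z_f,\CC)$. The derivative of $u/f$ in the
direction $v$ is $-uv/f^2$, so \eqref{eq-ivhs} holds in the cohomology of
$Z_f$. The kernel of $H^{n-1}(\bar Z_f)\to H^{n-1}(Z_f)$ is a
subvariation without $(n-1,0)$-part. A complementary subvariation
contains $H^{n-1,0}$ and embeds in $H^{n-1}(Z_f)$, strictly for the Hodge
filtration. Thus \eqref{eq-ivhs} holds on $\bar Z_f$ as well.
\end{proof}

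We call two hypersurfaces of $(\CC^*)^n$ \emph{Cremona equivalent} if a
birational automorphism of the torus maps one birationally onto the
other. We call the germ of $M_A(\beta)$ at $p$ \emph{equivalent} to the
germ of $M_{A'}(\beta')$ at $p'$ if their solution spaces correspond
under a biholomorphism $(\CC^A,p)\to(\CC^{A'},p')$ followed by
multiplication with an invertible holomorphic function.

\begin{thm}\label{thm-gkz}
There are $w$ and $\eps>0$, depending only on $n$, with the following
property. For each $\Delta$ of width at least $w$ there is a Zariski
closed set $\calB\subseteq\CC^A$ of codimension at least $\eps|A|$ such
that, whenever
\begin{itemize}
\item $\Delta'$ has width at least $w$,
\item $p\in\CC^A\smallsetminus\calB$ and $p'\in\CC^{A'}$ are
nondegenerate, and
\item the germs of $M_A(\beta)$ at $p$ and of $M_{A'}(\beta')$ at $p'$
are equivalent for some $\beta$ and $\beta'$, or
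$Q_A(p)\cong Q_{A'}(p')$ as graded algebras,
\end{itemize}
the hypersurfaces $Z_p$ and $Z_{p'}$ are Cremona equivalent.
\end{thm}

\begin{proof}
Let $\calB_\eps$ be the set of $f\in V$ for which
$(f,\theta_if,\theta_i\theta_jf)_{i\le j}$ is a zero of some nonzero
polynomial of degree at most two with coefficients in
$\calL(\eps(\Delta-\Delta))$. These polynomials form a projective space,
so $\calB_\eps$ is closed. It is defined over $\QQ$.

We claim that, for suitable $\eps$ and $w$, its codimension is at least
$\eps|A|$. Otherwise take counterexamples with $\eps=1/\nu$ and $w=\nu$.
A generic point over $\bar\QQ$ of a largest component of $\calB_\eps$ is
free by Lemma~\ref{lem-free}. This contradicts Lemma~\ref{lem-toric}(2).

Fix such an $\eps$, put $\calB=\calB_\eps$, and suppose that the theorem
fails for all $w=\nu\gg0$. The counterexamples give two frames, and $f$
is free by Lemma~\ref{lem-toric}(2). An equivalence of germs transforms
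the symbols described in Lemma~\ref{lem-symbol} by its differential. An
isomorphism of the rings $Q$ lifts in degree one to a map between $V'$
and $V$, which can be taken bijective. In either case we get a linear
isomorphism $\alpha=\tau\colon V'\to V$ that satisfies \eqref{eq-match}
with $J=\boldw V$ and $J'=\boldw'V'$. Theorem~\ref{thm-main} now gives a
contradiction.
\end{proof}

\subsection{Hypersurfaces in tori}

\begin{thm}\label{thm-toric}
There are $w$ and $\eps>0$, depending only on $n$, with the following
property. For each $\Delta$ of width at least $w$ there is a countable
union $\calB\subseteq\CC^A$ of subvarieties of codimension at least
$\eps|A|$ such that, whenever $\Delta'$ has width at least $w$ and the
points $p\in\CC^A\smallsetminus\calB$ and $p'\in\CC^{A'}$ are
nondegenerate, the following are equivalent:
\begin{enumerate}
\item $H_\tr(Z_p)\cong H_\tr(Z_{p'})$ as rational Hodge structures;
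\item $Z_p$ and $Z_{p'}$ are birational;
\item $Z_p$ and $Z_{p'}$ are Cremona equivalent.
\end{enumerate}
\end{thm}

\begin{proof}
Only the implication from (1) to (3) needs proof. There are countably
many pairs of polytopes, so one countable field $\kk$ is a field of
definition for all the frames of Lemma~\ref{lem-toric}. Let $\calB$ be
the union of all subvarieties of $\CC^A$ that are defined over $\kk$ and
have codimension at least $\eps|A|$. If the theorem fails, take
counterexamples with $w=\nu$ and $\eps=1/\nu$. They give two Hodge frames
with $\trdeg_\kk\kk(f)\ge(1-1/\nu)|A|\sim N$. This contradicts
Corollary~\ref{cor-hodge}.
\end{proof}

\begin{rmk}
Some hypothesis on $\Delta$ is necessary. Every elliptic curve is
isogenous to infinitely many others, so the theorem fails for plane
cubics. It also fails for plane quartics and for quartic surfaces; see
the introduction of \cite{Voi}.
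\end{rmk}

\subsection{Hypersurfaces in an arbitrary variety}

As in \cite{Gre85}, a statement holds for \emph{sufficiently ample} $L$
if there is a line bundle $L_0$ such that it holds whenever
$L\otimes L_0^{-1}$ is ample. By Fujita's vanishing theorem
\cite[Thm.~1.4.35]{Laz}, twisting a fixed vector bundle by a sufficiently
ample line bundle makes it globally generated and kills its higher
cohomology. By Serre duality, twisting by the inverse kills the
cohomology in degrees below $n$.

\begin{lem}\label{lem-ample}
For each $\nu$ let $Y$ be a smooth projective $n$-fold, and let $L$ be
sufficiently ample in terms of $Y$ and $\nu$. Then any $f\in V=H^0(L)$
with smooth zero divisor $\bar Z_f$ belongs to a Hodge frame whose family
is that of the smooth members of $|L|$. The data $D,d,X,\theta_i$ and the
embedding $V\subseteq F$ do not depend on $f$.
\end{lem}

\begin{proof}
Let $d=\nu$. Choose a transcendence basis $t_1,\ldots,t_n$ of $F$. Put
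$\theta_i=\del/\del t_i$ and $K=\ddiv(dt_1\wedge\cdots\wedge dt_n)$. Fix
an effective divisor $E_0\ge\pm K$ that bounds the poles of all
$\theta_i$ and $dt_i$.

We write line bundles additively. The N\'eron--Severi group is finitely
generated, so we can choose $M$ such that $L-(2d-1)M$ lies in a finite
set of numerical classes independent of $L$. As $L$ is sufficiently
ample, so are $M$, $2dM-L$ and $L-(2d-2)M$. Choose $D_0\in|M|$ and
$E\in|2dM-L|$. Put $D=2D_0$, and identify $L$ with $\calO(dD-E)$. Then
(F1) holds by Lemma~\ref{lem-F1}.

Put $E_1=E_0+E+D$. Both $D-E_0$ and $D-E$ are sufficiently ample, so
there is $0\ne a\in F_3$ with $\ddiv(a)+3D\ge E_1$. Let $X$ be the
complement of $D$ and of the zeros of $a$. Then
\[
a^2F_{d-6}\subseteq G:=H^0(K+L-E_1)\subseteq H^0(K+L)\subseteq a^{-1}F_{d+3},
\qquad G\subseteq V\subseteq F_d.
\]
So $G$, $V$ and $H^0(K+L)$ are big. The algebra $\calO(X)$ is generated
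by $F_{n+1}$ and $1/a$, and $\theta_iF_j\subseteq a^{-1}F_{j+3}$. Since
$L\cdot D^{n-1}\ge(d-1)D^n$, no member of $|sD|$ with $s<d-1$ contains
the irreducible divisor $\bar Z_f$. This proves (F2), with
$Z=\bar Z_f\cap X$.

Let $\Sigma$ be the bundle of differential operators $L\to L$ of order at
most one. It is an extension of $T_Y$ by $\calO_Y$. The rational sections
$1,\theta_1,\ldots,\theta_n$ identify its generic fiber with
$W\otimes F$. A local generator of $L\subseteq F$ has zeros and poles
only along $D+E$, so its logarithmic derivative has at most simple poles
there. Consequently
\[
W\otimes\calO(-E_1)\subseteq\Sigma\subseteq W\otimes\calO(E_1).
\]
Evaluation at $f$ is a map $\Sigma\to L$, and it is surjective because
$\bar Z_f$ is smooth. Its Koszul complex is therefore exact, and the
differential is $\iota$.

Consider a cycle as in (F3). After multiplication by a fixed small
function it is a section of $\bigwedge^i\Sigma((2d+s)D)$, with
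$0<s=o(d)$. It is the boundary of a section of
$\bigwedge^{i+1}\Sigma((d+s)D+E)$, and hence of an element with
coefficients in $F\lev1$, provided that
\[
\textstyle H^q\bigl(Y,\bigwedge^{i+1+q}\Sigma\otimes
\calO(sD+2E-(q-1)L)\bigr)=0\qquad\text{for }1\le q\le n-i.
\]
The exterior powers of $\Sigma$ are extensions of exterior powers of
$T_Y$. For $q=1$ the twist is sufficiently ample. For $2\le q\le n-1$ its
inverse, $(q-2)L+(d-s-3)D+3(D-E)$, is sufficiently ample. So these groups
vanish, and (F3) holds.

Let $U$ be a complement of $fH^0(K)$ in $H^0(K+L)$. By adjunction it
embeds in $H^{n-1,0}(\bar Z_f)$ with codimension at most $h^1(K)$. We may
assume that $h^0(K)+h^1(K)\le N/\nu$, so $U$ is big and this codimension
is $o(N)$. By Griffiths' theorem, $\nabla_vu$ is the cup product of $u$
with the Kodaira--Spencer class of $v$. Up to sign, this is the image of
$uv|_{\bar Z_f}$ under the connecting map of
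\[
0\longrightarrow T_{\bar Z_f}(K+L)\longrightarrow T_Y(K+L)|_{\bar Z_f}
\xrightarrow{\ df\ }\calO_{\bar Z_f}(K+2L)\longrightarrow0.
\]
Thus \eqref{eq-ivhs} holds for the space $J\subseteq H^0(K+2L)$ of
sections whose restriction to $\bar Z_f$ is the image under $df$ of a
global section.

For $g\in G$, the operators $g$ and $g\theta_i$ are sections of
$\Sigma(K+L)$. Hence $\boldw G\subseteq J$. Conversely, both
$H^1(T_Y(K+D))$ and $H^1(K+L+D)$ vanish, so every section of
$T_Y(K+L)|_{\bar Z_f}$ lifts to a section of $\Sigma(K+L+D)$. An element
of $J$ therefore differs from the value at $f$ of such an operator by an
element of $fH^0(K+L+D)$. This gives $J\subseteq\boldw F\lev1$, so $J$ is
a Jacobian space.
\end{proof}

\begin{thm}\label{thm-ample}
There is $\eps>0$, depending only on $n$, with the following property.
Let $Y$ be a smooth projective variety of dimension $n\ge2$, and let $L$
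be sufficiently ample. Then there is a countable union
$\calB\subseteq H^0(L)$ of subvarieties of codimension at least
$\eps h^0(L)$ such that
\[
H_\tr(\bar Z_f)\cong H_\tr(\bar Z_{f'})\quad\Longrightarrow\quad
\bar Z_f\cong\bar Z_{f'}
\]
for all $f\in H^0(L)\smallsetminus\calB$ and $f'\in H^0(L)$ with smooth
zero divisors.
\end{thm}

\begin{proof}
Suppose not. Then for each $\nu$ there is a variety $Y$ on which the
claim with $\eps=1/\nu$ fails for arbitrarily ample $L$. Choose such an
$L$ to which Lemma~\ref{lem-ample} applies, with $K_Y+L$ ample. A field
of definition $\kk$ can be chosen independently of $f$ and $f'$. Let
$\calB$ be the union of the subvarieties over $\kk$ of codimension at
least $\eps h^0(L)$. As the claim fails, there are $f\notin\calB$ and
$f'$ whose zero divisors are not isomorphic but have isomorphic $H_\tr$.
By Corollary~\ref{cor-hodge}, these divisors are birational for
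$\nu\gg0$. Their canonical bundles are ample, so they are isomorphic, a
contradiction.
\end{proof}

\begin{cor}\label{cor-period}
In the situation of Theorem~\ref{thm-ample} there is a Zariski closed set
$\calB_0\subseteq H^0(L)$, of codimension at least $\eps h^0(L)$, with
the following property. If $f\notin\calB_0$, and if the smooth divisors
$\bar Z_f$ and $\bar Z_{f'}$ have isomorphic polarized integral Hodge
structures on their primitive middle cohomology modulo torsion, then
$\bar Z_f\cong\bar Z_{f'}$.
\end{cor}

\begin{proof}
Hodge isometries are integral Hodge classes of a fixed norm. By
\cite{CDK}, the pairs $(f,f')$ that admit one form an algebraic set. The
pairs with $\bar Z_f\cong\bar Z_{f'}$ form a constructible set, since
these varieties are canonically polarized. Hence the set of $f$ for which
the assertion fails is constructible. It lies in the set $\calB$ of
Theorem~\ref{thm-ample}, so its closure has codimension at least
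$\eps h^0(L)$.
\end{proof}

\begin{exa}
Let $Y=\PP^n$ and $L=\calO(r)$ with $r\gg0$. Then the period map is
injective on isomorphism classes outside a closed set of codimension at
least $\eps r^n/n!$. An irreducible family of smaller codimension is not
contained in $\calB$. Its very general member is therefore determined,
among all smooth hypersurfaces of degree $r$, by its rational Hodge
structure. This applies, for instance, to the smooth hypersurfaces that
contain a fixed subvariety and to those with a prescribed hyperplane
section, since these families have codimension $O(r^{n-1})$.
\end{exa}

\end{document}
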